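\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conditions}[theorem]{Conditions}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PW}{\mathcal{P}}
\newcommand{\mus}{\mu_\star}
\newcommand{\rhos}{\rho_\star}
\newcommand{\sv}{\mathsf{s}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sinc}{sinc}

\title{Superresolution up to the Critical Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines how many randomly placed point sources per unit volume a diffraction-limited instrument can resolve. Let the point spread function have passband $\Omega\subset\R^d$, where $d\ge2$. We prove that there is a sharp transition at the density $|\Omega|/(d+1)$. Below it, all $M$ locations and intensities are recovered with no separation condition, and noise is amplified by a factor polynomial in $M$. Above it, exponentially small noise forces every estimator to make an error of inverse polynomial size. For the Airy disk with cutoff frequency $f_c$, the number of photons required passes from polynomial to exponential at exactly $\pi f_c^2/3$ sources per unit area. Convex programming succeeds up to $\pi f_c^2/4$. The main tool is a probabilistic converse to Landau's density theorem for band-limited interpolation.
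\end{abstract}

\section{Introduction}

How many point sources can be resolved in a single blurred image? Classical optics answers with a minimum distance. Schiebinger, Robeva and Recht~\cite{SRR} showed that in one dimension, with a Gaussian blur and no noise, no minimum distance is needed. They asked what happens with noise, in higher dimensions, and for the Airy function. Their last experiment shows the regime that matters in microscopy: a large field, filled with sources at a fixed density, some of which fall very close together. We find the limit of superresolution in this regime.

Let $d\ge 2$ and $B=[0,L]^d$. The image takes the form
\begin{equation}
x(s)=\sum_{i=1}^M c_i\,\psi(s-t_i)=(\psi*\mus)(s),\qquad \mus=\sum_{i=1}^M c_i\delta_{t_i}.
\end{equation}
The point spread function $\psi$ is known. The locations $t_i\in B$, the intensities $c_i\in(0,1]$ and their number $M$ are not. We observe a function $\tilde x$ with $\|\tilde x-x\|\le\sigma$, where $\|\cdot\|$ is the norm of $L^2(\R^d)$. The noise is otherwise arbitrary and may depend on the sources. We keep $\psi$ fixed and let $L$ grow.

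The natural estimate is the sparsest positive measure that explains the data:
\begin{equation}\label{Primal}
\begin{aligned}
\underset{\mu}{\textnormal{minimize}}&\quad \#\supp\mu\\
\textnormal{subject to}&\quad \|\psi*\mu-\tilde x\|\le\sigma,\qquad \supp\mu\subset B,\qquad \mu\ge0 .
\end{aligned}
\end{equation}
Write $\hat\psi(\xi)=\int\psi(s)e^{-2\pi i\xi\cdot s}\,ds$, and let $\Omega=\{\xi:\hat\psi(\xi)\neq0\}$ be the passband. The image carries $|\Omega|$ real degrees of freedom per unit volume, and each source has $d+1$ unknowns. This suggests the critical density
\[
\rhos=\frac{|\Omega|}{d+1}.
\]
Our main result, Theorem~\ref{ThmMain}, shows that~\eqref{Primal} recovers every source stably at all densities below $\rhos$. Theorem~\ref{ThmConverse} shows that no method does so above $\rhos$. Theorem~\ref{ThmConvex} shows that for a convex passband and densities below $2^{-d}|\Omega|$, the objective can be dropped, leaving a convex program.

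\subsection{Main Result}

Some randomness is necessary. A row of closely spaced sources along a line has vanishing density, yet it is exponentially hard to resolve~\cite{Moitra}. We assume only that the law of the sources does not concentrate on small sets.

\begin{conditions}\label{Cond}
We impose one condition on the instrument and one on the sources.
\begin{description}
\item[\textnormal{\textsc{Passband}}] The function $\psi$ is real, lies in $L^1\cap L^2$, and has $\hat\psi(0)\ne0$.
\item[\textnormal{\textsc{Diffuseness}}] There is $K\ge1$ such that, for all $n$ and all Borel $f\ge0$ on $(B\times(0,1])^n$,
\[
\mathbb E\sum_{i_1,\dots,i_n\ \mathrm{distinct}}f\big((t_{i_1},c_{i_1}),\dots,(t_{i_n},c_{i_n})\big)\le K^n\int f .
\]
\end{description}
\end{conditions}

\textsc{Diffuseness} holds for Poisson processes of bounded intensity, and for independent sources whose probability densities have a bounded sum. In particular, it holds for any deterministic configuration with boundedly many sources per unit cube, once the locations and intensities are independently perturbed by a small fixed amount.

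Put $X=\{t_1,\dots,t_M\}$. An \emph{$r$-cell} is a half-open cube of the grid $r\Z^d$. A set is \emph{$(\rho,r)$-sparse} if it has at most $\rho r^d$ points in each $r$-cell. If $\mu=\sum c_i'\delta_{t_i'}$ has exactly $M$ atoms, let $\err(\mu)$ be the largest of the numbers $|t_i'-t_i|$ and $|c_i'-c_i|$, minimized over orderings of the atoms. Otherwise let $\err(\mu)=\infty$.

\begin{theorem}\label{ThmMain}
Assume Conditions~\ref{Cond} and let $0<\rho<\rhos$. There is $C=C(\psi,\rho,K)$ such that, for $L\ge C$ and $\log L\le r\le L$, the following holds outside an event of probability $1/L$. If $X$ is $(\rho,r)$-sparse and $\sigma\le e^{-Cr}$, then every feasible point $\mu$ of~\eqref{Primal} with $\#\supp\mu\le M$, and so every optimal solution, satisfies
\[
\err(\mu)\le e^{Cr}\sigma .
\]
\end{theorem}

In the \emph{uniform model of density $\rho$}, there are $M=\lfloor\rho L^d\rfloor$ independent sources, uniformly distributed in $B\times(0,1]$. By Chernoff's bound, $X$ is then $(\rho',\log L)$-sparse with probability $1-o(1)$ for every $\rho'>\rho$. Below $\rhos$ the theorem therefore gives $\err(\mu)\le M^C\sigma$ whenever $\sigma\le M^{-C}$. The constant $\rhos$ cannot be improved.

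\begin{theorem}\label{ThmConverse}
Assume \textsc{Passband}, and let $\Omega$ be bounded with $|\partial\Omega|=0$. Consider the uniform model of density $\rho>\rhos$. There are $C,c>0$ such that, for $C\le r\le L$, one can couple $\mus$ with a measure $\tilde\mu$ of the same law so that $\|\psi*\tilde\mu-x\|\le e^{-cr}$, and every estimator $\hat\mu$ computed from $\tilde x=\psi*\tilde\mu$ satisfies
\[
\mathbb P\big(\err(\hat\mu)\le\eta\big)\le r^C\eta+e^{-cr}\qquad\text{for all }\eta>0 .
\]
\end{theorem}

Thus the error is linear in $\sigma$ below $\rhos$. Above $\rhos$, it stays above a negative power of $\log(1/\sigma)$ all the way down to $\sigma=e^{-cL}$.

\begin{theorem}\label{ThmConvex}
Assume Conditions~\ref{Cond}, let $\Omega$ be convex, and let $0<\rho<2^{-d}|\Omega|$. There is $C$ such that, for $L\ge C$ and $\log L\le r\le L$, the following holds outside an event of probability $1/L$. If $X$ is $(\rho,r)$-sparse, then every feasible point $\mu$ of~\eqref{Primal}, atomic or not, satisfies
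\[
\Big|\int f\,d\mu-\int f\,d\mus\Big|\le e^{Cr}\sigma\,\|f\|_{C^2}\qquad\text{for all }f\in C^2(\R^d).
\]
\end{theorem}

For a Gaussian we have $\Omega=\R^d$, so Theorems~\ref{ThmMain} and~\ref{ThmConvex} apply at every density. For the Airy function, normalized to have integral one, $\Omega$ is the open disk of radius $f_c$. An exposure of length $T$ records photons that form a Poisson process of intensity $Tx$.

\begin{corollary}\label{CorAiry}
Consider the Airy function and the uniform model of density $\rho$, with $M\to\infty$. There are $C,c>0$, depending on $\rho$ and $f_c$, such that the following hold.
\begin{enumerate}
\item[(a)] If $\rho<\pi f_c^2/3$, then for every $\eta\in(0,1]$ an exposure $T=M^C\eta^{-2}$ suffices to obtain $\err\le\eta$ with probability $1-o(1)$.
\item[(b)] If $\rho>\pi f_c^2/3$ and $T\le e^{c\sqrt M}$, then every estimator has $\err\ge M^{-C}$ with probability $1-o(1)$.
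\end{enumerate}
\end{corollary}

\subsection{Foundations: Landau's Density and Terracini's Lemma}

The proofs in~\cite{SRR} rest on Tchebycheff systems, which have no counterpart in several variables. Two other classical ideas take their place here.

The first is Landau's theorem~\cite{Landau}: a set on which functions with spectrum in $\Omega$ can interpolate stably has density at most $|\Omega|$. In several variables the converse fails for general sets. Proposition~\ref{PropInterp} shows that it holds for random sets if a polynomial loss is allowed. It also covers interpolation of values and gradients together, where the threshold becomes $|\Omega|/(d+1)$.

The second is Terracini's lemma on secant varieties. If a generic sum of $M$ sources had a second representation of the same length, the two representations would have the same tangent space. Together with the Alexander--Hirschowitz theorem~\cite{AH}, this observation underlies the generic uniqueness of symmetric tensor decompositions~\cite{COV}. Those results are qualitative. We need a quantitative and local version, which we obtain from a volume estimate in the style of Yomdin~\cite{YC}.

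\subsection{Prior art and related work}

Most stability guarantees for large $M$ assume separation, following Cand\`es and Fernandez-Granda~\cite{CFG}. In one dimension, Moitra~\cite{Moitra} located the transition from polynomial to exponential noise amplification at separation $1/f_c$. Earlier, Donoho~\cite{Donoho} had tied stability on a one-dimensional grid to Beurling densities.

The closest work to ours is that of Chen and Moitra~\cite{CM}, who proposed defining the diffraction limit as the point where the number of photons passes from polynomial to exponential. For worst-case Airy disks they placed the critical separation between $\sqrt{4/3}/f_c$ and about $1.53/f_c$. Hockmann and Kunis~\cite{HK} showed that the problem is well conditioned above the Rayleigh distance $1.22/f_c$. We adopt the criterion of~\cite{CM} but apply it to typical configurations. By the hexagonal packing bound, sets with separation $\sqrt{4/3}/f_c$ have asymptotic density below $0.87f_c^2$. Our threshold is about $1.047f_c^2$. It therefore lies beyond the reach of any polynomial guarantee based on separation alone.

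Without separation, the results of~\cite{SRR} were extended to product kernels in higher dimensions by Eftekhari, Bendory and Tang~\cite{EBT} and by Kurmanbek and Robeva~\cite{KR}. Clusters of sources were analyzed by Poon and Peyr\'e~\cite{PP}, Liu and Zhang~\cite{LZ}, and Diab and Batenkov~\cite{DB}. The last of these papers finds that generic clusters are better conditioned than collinear ones. Morgenshtern and Cand\`es~\cite{MC} treat unions of a few well-separated sets on a grid. These results do not give polynomial bounds for a large field of random sources at a fixed density.

Comparing unknowns with bandwidth is the principle behind sampling at the rate of innovation~\cite{VMB}. For discrete signals and random measurement matrices, the corresponding threshold is due to Wu and Verd\'u~\cite{WV}. Here the measurement operator is fixed by the optics. Finally, we borrow three devices from the multivariate Prony method~\cite{KMO,KPRO}: the factorization of the moment matrix, the sum-of-squares certificate, and the fact that an interpolating set is cut out by polynomials of one degree more.

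\section{Proofs}

We first reduce Theorem~\ref{ThmMain} to three propositions, and then prove these and the remaining results.

\paragraph{Notation Glossary}
\begin{itemize}
\item For vectors, $|\cdot|$ is the maximum norm and $|\cdot|_2$ the Euclidean norm. For regions, $|\cdot|$ is volume. The $k$th largest singular value of a matrix is $\sv_k$.
\item We write $\square_\beta=[-\beta,\beta]^d$ and, once $\beta$ is fixed, $U_k=U+\square_{k\beta}$. If $W$ is a cube of side $\ell$, then $W^\theta$ is the concentric cube of side $(1-\theta)\ell$. Also $\sinc u=(\sin u)/u$.
\item $\PW(U)$ is the space of complex $L^2$ functions with spectrum in $U$. Spectra add under multiplication. If $g$ has spectrum in a fixed bounded set, then $\|g\|_\infty\le C\|g\|$, and its derivatives of order $k$ are at most $C^k\|g\|_\infty$ (Bernstein's inequality).
\item The \emph{jets} of $g$ are $J^0g=g$ and $J^1g=(g,\nabla g)$. They have $n_j=1+jd$ components.
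\item Constants $C,c>0$ and those in $O(\cdot)$ never depend on $L$, $r$, $\sigma$ or the realization of the sources. We take $L$ large after all constants have been chosen. Since $r\ge\log L$, every power of $L$ is $e^{O(r)}$.
\end{itemize}
By \textsc{Diffuseness} with $n=1,2$, outside an event of probability $O(L^{-3})$ we have
\begin{equation}\label{EqRegular}
|t_i-t_k|\ge L^{-3}\quad(i\ne k),\qquad c_i\ge L^{-d-3}.
\end{equation}
We assume this in all proofs of recovery.

\subsection{Proof of Theorem~\ref{ThmMain}}\label{SecMain}

\begin{definition}
A finite set $Y$ is \emph{$(j,U,\kappa)$-interpolating} if, for all data $v:Y\to\mathbb C^{n_j}$ bounded by $1$, there is $g\in\PW(U)$ with $J^jg=v$ on $Y$ and $\|g\|\le\kappa$.
\end{definition}

If all data bounded by $1$ can be matched to within $1/2$ with norm at most $\kappa$, then iterating on the residual matches them exactly with norm at most $2\kappa$. We refer to this as \emph{iteration}.

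\begin{proposition}\label{PropInterp}
Let $j\in\{0,1\}$, and let $U$ be a finite union of closed cubes with $|U|>n_j\rho$. There is $C=C(U,\rho,K)$ such that, for large $L$ and any $r\ge\log L$, with probability at least $1-L^{-2}$ every $(\rho,r)$-sparse subset of $X$ is $(j,U,e^{Cr})$-interpolating.
\end{proposition}

The set $\Omega$ is open, symmetric and contains $0$. Fix a finite union of closed cubes $U\ni0$ and $\beta\in(0,1)$ with $|U|>(d+1)\rho$ and $U_5\subset\Omega$. Suppose that $X$ is $(\rho,r)$-sparse, so that $M\le CL^d$. By Proposition~\ref{PropInterp} there is a deterministic $\kappa$, with $e^r\le\kappa\le e^{O(r)}$, for which we may assume:
\begin{equation}\label{EqKappa}
\begin{gathered}
X\text{ is }(1,U,\kappa)\text{-interpolating},\\
\text{every $(\beta^d,r)$-sparse subset of $X$ is $(0,\square_\beta,\kappa)$-interpolating.}
\end{gathered}
\end{equation}

Let $\mu$ be feasible, with support $X'$ and $\#X'\le M$. Since $|\hat\psi|$ is bounded below on $-U_5$, Plancherel's theorem gives
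\begin{equation}\label{EqData}
\Big|\int g\,d(\mu-\mus)\Big|\le C\sigma\|g\|\qquad\text{for }g\in\PW(U_5).
\end{equation}
The function $\phi(t)=\prod_\alpha\sinc^2(t_\alpha/L)$ has spectrum in $\square_{1/L}$ and norm $O(L^{d/2})$, and $c\le\phi\le1$ on $B$. Applying~\eqref{EqData} to it shows that $\mu(B)\le CL^d$.

Put $b=5d+7$ and $\eta=\kappa^{-b-2}$. Call a source \emph{missed} if no point of $X'$ lies within distance $\eta$ of it. For every other source $t$, choose one such point $t'$ as its \emph{partner}. Partners are distinct by~\eqref{EqRegular}. The remaining points of $X'$ are \emph{spurious}. Let $Z$ be the set of missed sources and $Z'$ the set of spurious points. Then
\begin{equation}\label{EqCount}
\#Z'\le\#Z .
\end{equation}
When $t'\ne t$, the divided difference $(g(t')-g(t))/|t'-t|_2$ is within $C\eta\|g\|$ of a directional derivative at $t$. Since $C\eta\kappa\le1/2$, iteration gives the following.
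\begin{quote}
$(*)$\quad Any values on $X$ and any divided differences, all bounded by $1$, are attained by some $g\in\PW(U)$ with $\|g\|\le2\kappa$.
\end{quote}

The next two propositions say that a missed source costs more than one spurious point. Each holds for all $\mu$ as above, outside an event of probability $O(L^{-2})$, provided that $\sigma\le e^{-Cr}$. Here $C$ may depend on the parameters in the statement.

\begin{proposition}\label{PropScattered}
For every integer $m\ge1$ there is $\rho_m>0$ with the following property. For any fixed integer $A\ge1$, every $(\rho_m,Ar)$-sparse set $S\subset Z$ satisfies $\#Z'\ge m\,\#S$.
\end{proposition}

\begin{proposition}\label{PropCrowded}
There is $\gamma>0$ with the following property. For every $\eps>0$ there is an integer $A\ge1$ such that every $Ar$-cell $W$ satisfies
\[
\#(Z'\cap W)\ge(1+\gamma)\,\#(Z\cap W)-\eps|W| .
\]
\end{proposition}

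Choose $m$ with $1/m+1/(1+\gamma/2)<1$, and take $A$ from Proposition~\ref{PropCrowded} with $\eps=\gamma\rho_m/2$. Call an $Ar$-cell $W$ crowded if $\#(Z\cap W)>\rho_m|W|$. A crowded cell has $\#(Z'\cap W)\ge(1+\gamma/2)\#(Z\cap W)$. The missed sources in the other cells form a $(\rho_m,Ar)$-sparse set. Hence
\[
\#Z\le\Big(\frac1m+\frac1{1+\gamma/2}\Big)\#Z' .
\]
With~\eqref{EqCount} this forces $Z=Z'=\emptyset$. So $\mu=\sum c_i'\delta_{t_i'}$, where $t_i'$ is the partner of $t_i$.

Apply~\eqref{EqData} to the function from $(*)$ with value $1$ at $t_i$ and all other data zero. This gives $|c_i'-c_i|\le C\kappa\sigma$, and in particular $c_i'\ge L^{-d-3}/2$. If $t_i'\ne t_i$, use next the function whose $i$th divided difference is $1$ and whose other data are zero. This gives $c_i'|t_i'-t_i|\le C\kappa\sigma$. Theorem~\ref{ThmMain} follows. \qed

\subsection{Proof of Proposition~\ref{PropInterp}}

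We work in windows whose side is a large multiple of $r$. We first interpolate at most of the points in a window, then remove the remaining points with a polynomial of low degree, and finally join the windows. Five elementary lemmas are needed.

\begin{lemma}\label{LemMatrix}
(a) If a matrix with $n$ columns has $\sv_k\ge a>0$, then some $k$ of its columns form a matrix with $\sv_k\ge a/n$.

(b) If an $n\times n$ matrix has determinant of modulus at least $a^n$ and norm at most $h$, where $h\ge1$, then $\sv_{n-k+1}\ge(a/h)^{n/k}$ for $1\le k\le n$.
\end{lemma}
\begin{proof}
For (a), project onto the top $k$ left singular vectors and choose $k$ columns of maximal volume. By Cramer's rule, each projected column is a combination of these with coefficients of modulus at most $1$. The coefficient matrix has norm at most $n$, and the claim follows. For (b), note that $a^n\le h^{n-k}\sv_{n-k+1}^k$.
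\end{proof}

\begin{lemma}\label{LemAvoid}
Let $V$ be bounded with $|V|>0$, and let $0<\delta,\zeta\le1\le\lambda$. Let $Y$ be $(j,V,\lambda)$-interpolating, and let $S$ be a finite set at distance at least $\zeta$ from $Y$. Then some $h\in\PW(V+\square_\delta)$ has $J^jh=0$ on $Y$, $|h|\ge1$ on $S$, and
\[
\|h\|\le C(V,\delta)\,\lambda\,(1+\#Y)(\#S)^2\zeta^{-j-1}.
\]
\end{lemma}
\begin{proof}
Fix $s\in S$ and $f\in\PW(V)$ with $f(s)=1$ and $\|f\|\le C$. For $y\in Y$ choose $\alpha$ with $|y_\alpha-s_\alpha|=|y-s|$. Put $u_y(t)=\sin(\omega(t_\alpha-s_\alpha))$, where $\omega=\min(\delta,1/|y-s|)$. Then $u_y(s)=0$ and $|u_y(y)|\ge\delta\zeta/2$. Let $g_y\in\PW(V)$ have the jet of $f/u_y$ at $y$, zero jets on the rest of $Y$, and norm at most $C\lambda\zeta^{-j-1}$. The function $h_s=f-\sum_yg_yu_y$ has zero jets on $Y$, and $h_s(s)=1$.

Now let $h=\sum_sa_sh_s$, with the $a_s$ independent and uniform in $[-2\#S,2\#S]$. Each event $|h(s)|<1$ has probability at most $1/(2\#S)$, so some choice avoids all of them.
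\end{proof}

For fixed $\beta\in(0,1)$ and large $R$, put $\nu=\lfloor\beta R/e\rfloor$ and $w_R(t)=\prod_\alpha\sinc^{\nu}(\beta t_\alpha/\nu)$. Both $w_R$ and $w_R^2$ have spectrum in $\square_\beta$, and
\begin{equation}\label{EqW}
w_R(0)=1,\qquad |w_R(t)|\le\min\{1,\;e^{-\nu}(R/|t|)^{\nu}\}.
\end{equation}

\begin{lemma}\label{LemWindow}
There is $c=c(\beta,d)>0$ such that the following holds, with $\tau=e^{-c\theta\ell}$, whenever $0<\theta<1/2$ and $\theta\ell$ is large. For each cube $W$ of side $\ell$ there is a cutoff $\chi\in\PW(\square_\beta)$ with $0\le\chi\le1$,
\[
|J^1(\chi-1)|\le\tau\ \text{ on }W^\theta,\qquad |J^1\chi(t)|\le\tau\,(1+\dist(t,W))^{-d-1}\ \text{ off }W .
\]
If $g$ is bounded and has spectrum in a fixed compact set $V$, then $g^\circ=\sum_{k\in\Z^d}(\chi g)(\cdot+k\ell)$ is a trigonometric polynomial. Its frequencies lie in $V_1\cap\ell^{-1}\Z^d$, its coefficients are at most $C\|g\|_\infty$, and $|J^1(g^\circ-\chi g)|\le C\tau\|g\|_\infty$ on $W$.
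\end{lemma}
\begin{proof}
Take $R=\theta\ell/8$ and $\chi=\mathbf 1_{W^{\theta/2}}*w_R^2/\int w_R^2$. Bernstein's inequality gives $\int w_R^2\ge c$ and $|J^1(w_R^2)|\le C|w_R|$. Both displayed jets are therefore at most $C\int_{|u|\ge2R+\dist(t,W)}|w_R(u)|\,du$, and~\eqref{EqW} gives the bounds. The Fourier coefficients of $g^\circ$ are $\ell^{-d}\widehat{\chi g}(\xi)$. On $W$, the terms with $k\neq0$ are controlled by the second bound.
\end{proof}

We use the Remez inequality of Brudnyi and Ganzburg~\cite{BG}. For a real polynomial $P$ of degree at most $D$, a cube $W$ and a measurable set $E\subset W$ of positive volume, it states that $\sup_W|P|\le(4d|W|/|E|)^D\sup_E|P|$. Consequently, for $0<p<1$,
\begin{equation}\label{EqRemez}
\big|\{t\in W:|P(t)|<(p/4d)^D\textstyle\sup_W|P|\}\big|\le p|W| .
\end{equation}

\begin{lemma}\label{LemRemez}
Let $V$ be bounded and $a,p\in(0,1)$. There is $C$ with the following property. If $g\in\PW(V)$, $\|g\|\le1$, and $\sup_W|g|\ge a$ on a cube $W$ of side $s\ge1$, then $|\{t\in W:|g(t)|<e^{-Cs}\}|\le p|W|$.
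\end{lemma}
\begin{proof}
Multiply $g$ by a unimodular constant so that $\sup_W|\operatorname{Re}g|\ge a$. By Bernstein's inequality, the Taylor polynomial of $\operatorname{Re}g$ of degree $D-1$ has error at most $C'(C's/D)^D$ on $W$. For a suitable $D=O(s)$ this is at most $\frac a4(p/4d)^D$. Now apply~\eqref{EqRemez} to the Taylor polynomial.
\end{proof}

Randomness enters through the next lemma. Suppose that a Borel rule assigns to each sequence $y_1,\dots,y_{l-1}$ in a cube $W$ a subset of $W$ of volume at most $p|W|$, where $p<1$. Call $y_l$ an \emph{accident} if it lies in that subset.

\begin{lemma}\label{LemAccident}
The probability that some $n$-point subset of $X\cap W$ has at least $k$ accidents in every ordering is at most $(2K|W|)^np^k/n!$.
\end{lemma}
\begin{proof}
Fix the set of indices of the accidents and integrate over $y_n,\dots,y_1$ in this order. This shows that the sequences with at least $k$ accidents have total volume at most $2^np^k|W|^n$. A subset as in the statement supplies $n!$ such sequences. Apply \textsc{Diffuseness} and Markov's inequality.
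\end{proof}

We now begin the proof. Choose a finite union of closed cubes $V$ and $\beta\in(0,1)$ with $|V|>n_j\rho$ and $V_5\subset U$. Let $\eps$ be small, let $A$ be a large integer, and put $\ell=Ar$. We choose $\eps$ first and $A$ second. A \emph{window} is a cube of side $\ell$ that is a union of $r$-cells and meets $B$. For large $L$ there are at most $L^d$ windows, and $\ell\le e^r$.

\paragraph{Step 1: most points.}
\emph{There are constants $C_\eps$ and $A_\eps$, independent of $A$, such that the following holds with probability $1-O(L^{-3})$ when $A$ is a multiple of $A_\eps$. For each window $W$, each $(\rho,r)$-sparse set $Y\subset X\cap W$ becomes $(j,V_2,e^{C_\eps r})$-interpolating after at most $(2+\rho)\eps\ell^d$ points are removed.}

For $g\in\PW(V_1)$ and $\Lambda\ge r$ define
\[
\|g\|_{Y,\Lambda}^2=\|g\|^2+e^{2\Lambda}\sum_{y\in Y}|J^jg(y)|_2^2,\qquad
f_{Y,\Lambda}(t)=\max\{|g(t)|^2:\|g\|_{Y,\Lambda}\le1\}.
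\]
The function $f_{Y,\Lambda}$ takes values in $[0,|V_1|]$ and decreases as $Y$ or $\Lambda$ increases. We claim that there are $a\in(0,1)$ and an integer $C_0$ such that
\begin{equation}\label{EqLandau}
\int_{W'}f_{Y,\Lambda}\ge2a|W'|
\end{equation}
for every cube $W'$ of side $s=C_0\Lambda$ that is a union of $r$-cells.

This is Landau's dimension count. Fix $\theta\in(0,1/2)$ with $(1-\theta)^d|V|>n_j\rho$. Consider trigonometric polynomials $P$ of period $(1-\theta)s$ with frequencies in $V$. They form a space of dimension $((1-\theta)^d|V|+o(1))s^d$, so those with zero jets on $Y\cap W'$ form a space of dimension at least $cs^d$. If such a $P$ has unit $L^2$ norm over a period, then $|J^1P|\le C$. Let $\chi$ be the cutoff of $W'$, and put $g=\chi P$. Then
\[
\int_{W'}|g|^2\ge\tfrac14,\qquad \|g\|_{Y,\Lambda}^2\le C+Ce^{2\Lambda}(\#Y)e^{-2c\theta s}.
\]
Since $\#Y\le\rho(L+r)^d=e^{O(r)}$, the last term is at most $1$ if $C_0$ is large. Take a basis $(g_k)$ of the space of all these $\chi P$ that is orthonormal for $\|\cdot\|_{Y,\Lambda}$. Then $f_{Y,\Lambda}\ge\sum|g_k|^2$ and $\int_{W'}|g_k|^2\ge c$. This proves~\eqref{EqLandau}.

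We need a similar bound with $\Lambda$ much larger than $s$, and we obtain it by pigeonholing over scales. Put $p=e^{-(2K+1)/\eps}$, and let $C_1$ be the constant of Lemma~\ref{LemRemez} for $V_1$, $\sqrt a$ and $p$. Put $C_2=(C_1+1)n_j\rho/\eps$, and fix an integer $C_3>C_0(C_2+2)$. Set
\[
\Lambda_i=C_3^{\,i}r,\qquad I=\lceil|V_1|/(a\eps)\rceil,\qquad A_\eps=C_0C_3^{\,I}.
\]
By monotonicity, some $i$ with $0\le i<I$ has
\[
\int_W(f_{Y,\Lambda_i}-f_{Y,\Lambda_{i+1}})\le a\eps|W| .
\]
Partition $W$ into cubes of side $s=C_0\Lambda_i$. By~\eqref{EqLandau}, the cubes on which $\sup f_{Y,\Lambda_{i+1}}<a$ have total volume at most $\eps|W|$. They contain at most $\rho\eps\ell^d$ points of $Y$.

Given $y_1,\dots,y_{l-1}$, write $f=f_{\{y_1,\dots,y_{l-1}\},\Lambda_{i+1}}$. Declare $y_l$ an accident if $f(y_l)<e^{-2C_1s}$ although $\sup f\ge a$ on the cube containing $y_l$. By Lemma~\ref{LemRemez}, such points fill a volume of at most $p|W|$. Summing Lemma~\ref{LemAccident} over $n$, with $k=\eps\ell^d$, gives a failure probability of $e^{2K\ell^d}p^{\eps\ell^d}=e^{-\ell^d}$. We may therefore assume that, for all $W$ and $i$, every subset of $X\cap W$ has an ordering with fewer than $\eps\ell^d$ accidents.

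Order $Y$ in this way. Remove the accidents and the points in the cubes where $\sup f_{Y,\Lambda_{i+1}}<a$. By monotonicity in $Y$, each remaining point $y$ has a function $g_y\in\PW(V_1)$ with
\[
\|g_y\|\le1,\qquad |g_y(y)|\ge e^{-C_1s},\qquad |J^jg_y|\le e^{-\Lambda_{i+1}}\ \text{ at all earlier points}.
\]
If $j=1$, add the $d$ functions $g_y(t)\sin(\beta(t_\alpha-y_\alpha))$, which lie in $\PW(V_2)$. Form the square matrix whose rows are the jets of all these functions at the remaining points. It has size $n\le n_j\rho\ell^d$ and bounded entries.

Replace the entries at earlier points by zero. This changes the matrix by at most $Cne^{-\Lambda_{i+1}}\le e^{-(C_2+1)s}$ in norm. The new matrix is block triangular. Its determinant has modulus at least $(\beta e^{-C_1s})^n$, and its norm is at most $Cn\le\beta e^s$. Let $k=\lceil\eps\ell^d\rceil$. If $n<k$, remove all the remaining points. Otherwise Lemma~\ref{LemMatrix}(b) shows that the original matrix has $\sv_{n-k+1}\ge\frac12e^{-C_2s}$. Select $n-k+1$ columns by Lemma~\ref{LemMatrix}(a), and remove the fewer than $k$ points that have lost a column. The rest is $(j,V_2,Cn^3e^{C_2s})$-interpolating. Since $s\le A_\eps r$, Step 1 is proved.

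\paragraph{Step 2: the remaining points.}
\emph{With probability $1-O(L^{-3})$ the following holds for each window $W$. Let $E\subset X\cap W$ have at most $(2+\rho)\eps\ell^d$ points, and let $y\in(X\cap W)\setminus E$. Then some polynomial $P$ has $P(y)=1$, $P=0$ on $E$, and}
\begin{equation}\label{EqPoly}
\deg P\le C\eps^{1/d}\ell,\qquad \log\sup_W|P|\le C(\eps^{1/(2d)}\ell+r),
\end{equation}
\emph{where $C$ is independent of $\eps$ and $A$.}

Put $N=K\ell^d$ and $\lambda=(d+3)\log L$. For $16\le n\le N$ set
\[
D_n=d\lceil n^{1/d}\rceil,\qquad p_n=\Big(\frac{n}{2e^2N}\Big)^2e^{-2\lambda/n},\qquad a_n=(p_n/4d)^{D_n}.
\]
In a sequence of length $n$, consider the real polynomials of degree at most $D_n$ that vanish at $y_1,\dots,y_{l-1}$ and have supremum norm $1$ on $W$. They exist by counting dimensions. Declare $y_l$ an accident if all of them have modulus less than $a_n$ there. By~\eqref{EqRemez}, such points fill a volume of at most $p_n|W|$. With $k=n/2$, the bound in Lemma~\ref{LemAccident} is at most $e^{-n-\lambda}$. After summing over $n$ and $W$, we may assume that every $n$-point subset of $X\cap W$ has an ordering with more than $n/2$ non-accidents.

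Suppose that $\#E=n\ge16$. Evaluating the polynomials of the non-accidents at those points gives a triangular matrix of size greater than $n/2$. Its entries have modulus at most $1$, and its diagonal entries have modulus at least $a_n$. Apply Lemma~\ref{LemMatrix}(b), with $k$ equal to half the size rounded up, and then Lemma~\ref{LemMatrix}(a). We find at least $n/4$ points of $E$ on which any data bounded by $1$ are interpolated by a polynomial of degree at most $D_n$ that is bounded by $n^4a_n^{-2}$ on $W$.

Split these points into two groups of at least $n/16$ each, and let $P_0$ equal $0$ on one group and $1$ on the other. One of $P_0$ and $1-P_0$ has modulus at least $1/2$ at $y$. Normalizing it, we obtain a factor that equals $1$ at $y$ and vanishes at $n/16$ or more points of $E$. The logarithm of its supremum on $W$ is at most
\[
Cn^{1/d}\big(1+\log(N/n)+\lambda/n\big)\le C\big((nN)^{1/(2d)}+\lambda n^{-1/2}\big),
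\]
where we used $d\ge2$. Repeat with the other points of $E$ until fewer than $16$ are left. The sizes decrease geometrically, so the degrees and the logarithms sum to the bounds in~\eqref{EqPoly}. By~\eqref{EqRegular}, each of the last points is removed by an affine factor bounded by $\ell L^3$ on $W$. This proves Step 2.

\paragraph{Step 3: joining the windows.}
Let $Y\subset X$ be $(\rho,r)$-sparse, and let $y\in Y$. Put $R=\ell/4$, and choose a window $W$ containing $\{t:|t-y|\le R+1\}$. Apply Step 1 to $Y\cap W$. Let $Y'$ consist of the retained points and $E$ of the removed points, with $y$ omitted from both. By Lemma~\ref{LemAvoid} and~\eqref{EqRegular}, some $h\in\PW(V_3)$ has zero jets on $Y'$, $|h(y)|\ge1$ and $\|h\|\le e^{(C_\eps+C)r}$.

Take $P$ from Step 2, of degree $D$, and put $H=P^2w_R(\cdot-y)$. This function has spectrum in $\square_\beta$. If $\eps$ is small, then $2D\le\nu$, where $\nu\ge\beta\ell/12$ is the exponent in~\eqref{EqW}. Chebyshev's inequality on lines through $y$ gives $|P(t)|\le(2|t-y|/R)^D\sup_W|P|$ for $|t-y|\ge R$. With $H_0=4^D\sup_W|P|^2$ we conclude that
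\[
|H|\le H_0\ \text{ everywhere},\qquad |H(t)|\le H_0e^{-\nu}\ \text{ for }|t-y|\ge R .
\]
The second derivatives of $H$ are at most $CH_0$. A finite difference of step $e^{-\nu/2}$ therefore gives $|\nabla H|\le CH_0e^{-\nu/2}$ off $W$.

The product $hH\in\PW(V_4)$ has modulus at least $1$ at $y$ and zero jets at the other points of $Y\cap W$. Its norm is at most
\[
\mathcal E=\exp\big(C\eps^{1/(2d)}\ell+(C_\eps+C)r\big),
\]
and its jets off $W$ are at most $\mathcal Ee^{-\nu/2}$. Multiply it by a combination of $1$ and the functions $\sin(\beta(t_\alpha-y_\alpha))$, with coefficients at most $C\mathcal E$, to obtain any prescribed jet at $y$ that is bounded by $1$. Summing over $y\in Y$, we match any data bounded by $1$ with a function in $\PW(V_5)$ of norm at most $C(\#Y)\mathcal E^2$. The error is at most
\[
C(\#Y)\,\mathcal E^2e^{-\beta\ell/24}.
\]
This is below $1/2$ if we take $\eps$ small and then $A$ large. Iteration completes the proof. \qed

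\subsection{Proof of Proposition~\ref{PropScattered}}

We return to the notation of Section~\ref{SecMain}. The following lemma shows that imitating a well-conditioned set of sources takes an equally large well-conditioned set of atoms.

\begin{lemma}\label{LemHankel}
Let $\lambda\ge L$, $\delta\le\beta$ and $\sigma\le\lambda^{-b}$. Let $S\subset X$ be $(0,\square_\delta,\lambda)$-interpolating, and let $Y\subset X'$. Suppose that $G\in\PW(U_3)$ satisfies
\[
\|G\|\le\lambda,\qquad |G|\ge\tfrac12\text{ on }S,\qquad G=0\text{ on }X\setminus S,\qquad |G|\le\lambda^{-b}\text{ on }X'\setminus Y .
\]
Then $Y$ has a $(0,\square_\delta,\lambda^b)$-interpolating subset with $\#S$ points.
\end{lemma}
\begin{proof}
For $s\in S$, let $q_s\in\PW(\square_\delta)$ equal $1$ at $s$ and $0$ on the rest of $S$, with $\|q_s\|\le\lambda$. Put
\[
\mathbf V=(q_s(y))_{s\in S,\,y\in Y},\qquad \mathbf D=\operatorname{diag}\big(\mu(\{y\})G(y)\big)_{y\in Y}.
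\]
Apply~\eqref{EqData} to the functions $Gq_sq_{s'}$. It shows that $\mathbf{VDV}^T$ is within $CL^{2d}\lambda^{3-b}$, in norm, of the diagonal matrix with entries $\mus(\{s\})G(s)$. By~\eqref{EqRegular}, the least singular value of $\mathbf{VDV}^T$ is thus at least $L^{-d-3}/4$. Since $\|\mathbf{DV}^T\|\le CL^{2d}\lambda^2$, we get $\sv_{\#S}(\mathbf V)\ge cL^{-3d-3}\lambda^{-2}$. Select $\#S$ columns by Lemma~\ref{LemMatrix}(a). On the corresponding points, combinations of the $q_s$ interpolate with constant $CL^{5d+3}\lambda^3\le\lambda^b$.
\end{proof}

Put $\delta=\beta/m$ and $\rho_m=\delta^d$. In the rest of this proof, $O(r)$ may depend on $m$ and $A$. By Proposition~\ref{PropInterp} at scale $Ar$, every $(\rho_m,Ar)$-sparse set $S\subset Z$ is $(0,\square_\delta,e^{O(r)})$-interpolating.

We construct disjoint sets $Y_1,\dots,Y_m\subset Z'$, each with $\#S$ points, together with functions $G_i\in\PW(U+\square_{2i\delta})$ of norm $e^{O(r)}$. Each $G_i$ will have $|G_i|\ge1$ on $S$, and will vanish on $X\setminus S$, on all partners, and on $Y_1,\dots,Y_i$.

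The function $G_0$ is supplied by $(*)$. Given $G_{i-1}$, apply Lemma~\ref{LemHankel} with $Y=Z'\setminus(Y_1\cup\dots\cup Y_{i-1})$. It yields a $(0,\square_\delta,e^{O(r)})$-interpolating set $Y_i\subset Y$ with $\#S$ points. The sources in $S$ are missed, so they are at distance at least $\eta$ from $Y_i$. By Lemma~\ref{LemAvoid}, some $h_i\in\PW(\square_{2\delta})$ of norm $e^{O(r)}$ vanishes on $Y_i$ and has $|h_i|\ge1$ on $S$. Put $G_i=G_{i-1}h_i$.

There are only $m$ steps, so a single bound $\sigma\le e^{-Cr}$ suffices for all of them. Hence $\#Z'\ge m\,\#S$. \qed

\subsection{Proof of Proposition~\ref{PropCrowded}}

Missed sources force the tangent spaces at $\mus$ and $\mu$ to differ. We show that only a tiny volume of sources admits such a competitor, unless the competitor has many extra atoms.

Put $\gamma_0=\min\{1,\beta^d/(2\rho)\}$ and $\gamma=\gamma_0/(d+1)$. Let $\theta$ be small, let $A$ be a large multiple of $\lceil\theta^{-2}\rceil$, and put $\ell=Ar$. In this proof, $C$ and $O(\cdot)$ do not depend on $\theta$ or $A$, and $L$ is so large that $\ell\le e^r$. Fix an $\ell$-cell $W$, with cutoff $\chi$ and $\tau=e^{-c\theta Ar}$, and assume that $\sigma\le\tau$. Write $n=\#(X\cap W)$ and $n'=\#(X'\cap W)$. It suffices to prove
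\begin{equation}\label{EqGoal}
n'\ge n+\gamma\,\#(Z\cap W)-C\theta\ell^d .
\end{equation}
Indeed, at most $C\theta\ell^d$ sources lie within $2\theta\ell$ of $\partial W$. So $W$ contains at most $n-\#(Z\cap W)+C\theta\ell^d$ partners, and the proposition follows with $\theta=c\eps$. Since $n\le\rho\ell^d$, inequality~\eqref{EqGoal} is trivial unless $n'\le2\rho\ell^d$, which we now assume.

\paragraph{The equations.}
Let $\varphi_1,\dots,\varphi_N$ be the real and imaginary parts of the functions $1^\circ(t)e^{2\pi i\xi\cdot t}$ with $\xi\in U_3\cap\ell^{-1}\Z^d$. Here $1^\circ$ is the periodization of $\chi$ from Lemma~\ref{LemWindow}, and $N\le C\ell^d$. For parameter vectors $z=(t_i,c_i)_{i\le n}$ and $z'=(t_i',c_i')_{i\le n'}$ define
\[
F_l(z,z')=\sum_{i\le n}c_i\varphi_l(t_i)-\sum_{i\le n'}c_i'\varphi_l(t_i'),\qquad l=1,\dots,N .
\]
The map $F$ is deterministic. Let $z$ and $z'$ now list the atoms of $\mus$ and $\mu$ in $W$. The function $\mathbf 1_W1^\circ$ is uniformly within $C\tau$ of $\chi$. Applying~\eqref{EqData} to $\chi(t)e^{2\pi i\xi\cdot t}$ therefore gives
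\begin{equation}\label{EqSmall}
|F(z,z')|\le e^{O(r)}\tau .
\end{equation}

\paragraph{Their rank.}
By keeping at most $\beta^dr^d$ points in each $r$-cell, choose a $(\beta^d,r)$-sparse set $S\subset Z\cap W^{2\theta}$ with $\#S\ge\gamma_0\#(Z\cap W^{2\theta})$. We claim that
\begin{equation}\label{EqRank}
\sv_k\big(DF(z,z')\big)\ge e^{-O(r)},\qquad\text{where }k=(d+1)\,\#(X\cap W^\theta)+\#S .
\end{equation}
Let $g\in\PW(U)$ equal $1$ on $S$ and $0$ on $X\setminus S$, with $\|g\|\le\kappa$. Let $G$ be the product of $g$ and the cutoff of the cube $W^\theta$. Let $Y$ consist of the points of $X'\cap W^\theta$ at distance more than $\eta$ from $X$. Any other point of $X'$ lies outside $W^\theta$ or within $\eta$ of $X\setminus S$. At such a point $|G|\le C\kappa(\sqrt\tau+\eta)\le\kappa^{-b}$. By~\eqref{EqKappa} and Lemma~\ref{LemHankel}, $Y$ contains a $(0,\square_\beta,\kappa^b)$-interpolating set $Y_0$ with $\#S$ points.

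Lemma~\ref{LemAvoid} gives $h\in\PW(U_1)$ of norm $e^{O(r)}$, with $J^1h=0$ on $X$ and $|h|\ge1$ on $Y_0$. We can now prescribe $1$-jets on $X$ and values on $Y_0$ together. First match the jets by~\eqref{EqKappa}, and then correct the values by adding $hq$ with $q\in\PW(\square_\beta)$. For data bounded by $1$, the resulting function $f\in\PW(U_2)$ has norm $e^{O(r)}$.

By Lemma~\ref{LemWindow}, $1^\circ f^\circ$ is a combination of the $\varphi_l$ with coefficients $e^{O(r)}$. Its jets on $W^\theta$ are within $e^{O(r)}\tau\le1/2$ of those of $f$. By iteration, such combinations match any data bounded by $1$ on $X\cap W^\theta$ and $Y_0$. So the $N\times k$ matrix of the corresponding jets and values of the $\varphi_l$ has $\sv_k\ge e^{-O(r)}$. Up to signs and factors $c_i\ge L^{-d-3}$, its columns are columns of $DF$. This proves~\eqref{EqRank}.

\paragraph{The volume estimate.}
Fix $n$, $n'$ and an integer $k$ with $(d+1)n'+\theta\ell^d\le k\le(d+1)(n+n')$. Call $z\in(\overline W\times[0,1])^n$ \emph{bad} if some $z'\in(\overline W\times[0,CL^d])^{n'}$ satisfies the inequalities in~\eqref{EqSmall} and~\eqref{EqRank} for this $k$, with the constants found above. We bound the volume of the set of bad $z$.

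Let $\Gamma$ be the unit neighborhood of the box in which $(z,z')$ ranges. On $\Gamma$ the first two derivatives of $F$ have norm $e^{O(r)}$. Since $A\theta$ is large, both inequalities persist, with larger constants, when $z'$ moves in a cube of side $\tau$. Let $\Sigma\subset\Gamma$ be the set where the weakened inequalities hold. By Fubini's theorem,
\[
|\{z\text{ bad}\}|\;\tau^{(d+1)n'}\le|\Sigma| .
\]

The matrix $DF$ has $e^{O(\ell^d)}$ minors of order $k$, and their squares sum to at least $\sv_k^{2k}$. So at each point of $\Sigma$ one of them has modulus at least $e^{-O(r\ell^d)}$. Fix this minor and the variables outside it. We obtain a map from $k$ variables to $k$ components of $F$.

These components are polynomials of degree $O(\ell)$ in the intensities and in the sines and cosines of $2\pi/\ell$ times the coordinates. After adjoining the equations $\sin^2+\cos^2=1$, B\'ezout's theorem shows that each value has at most $(C\ell)^k$ regular preimages in $\Gamma$. On $\Sigma$ the values lie in a cube of side $e^{O(r)}\tau$. Apply the change of variables formula, integrate over the other variables, and sum over the minors. This gives $|\Sigma|\le e^{O(r\ell^d)}\tau^k$, and hence
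\[
|\{z\text{ bad}\}|\le e^{O(r\ell^d)}\tau^{\theta\ell^d}\le\exp\big((C-c\theta^2A)\,r\ell^d\big).
\]

By \textsc{Diffuseness}, some $n$-tuple of sources is bad with probability at most $K^n$ times this volume. If $\theta^2A$ is large, the sum over $n$, $n'$, $k$ and the cells $W$ that meet $B$ is at most $L^{-2}$. Outside this event,~\eqref{EqSmall} and~\eqref{EqRank} force
\[
(d+1)\,\#(X\cap W^\theta)+\#S<(d+1)n'+\theta\ell^d .
\]
Since $W\setminus W^{2\theta}$ contains at most $C\theta\ell^d$ sources, this implies~\eqref{EqGoal}. \qed

\subsection{Proof of Theorem~\ref{ThmConverse}}

Above $\rhos$ the image is nearly determined by fewer polynomial measurements than there are unknowns. The next lemma shows that such measurements cannot locate a uniformly random point.

\begin{lemma}\label{LemFiber}
Let $\Phi:\R^m\to\R^N$ be a polynomial map of degree at most $D$, where $N<m$ and $D\ge1$. Let $a_1,\dots,a_k:\R^N\to\R$ be Borel functions. Let $E$ be the set of $z\in[0,1]^m$ each of whose coordinates is within $\eta$ of some $a_l(\Phi(z))$. Then $|E|\le 8km^3D\eta$.
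\end{lemma}

We first use the lemma. Fix $\rho'\in(\rhos,\rho)$. Since $|\partial\Omega|=0$, we can choose $\beta$ and $\theta$ so that
\[
|\overline\Omega+\square_{2\beta}|<(d+1)\rho'(1-\theta)^d .
\]
Let $W$ be the cube with $W^\theta=[0,r]^d$, and let $\ell$ be its side. For large $r$, the symmetric set $(\overline\Omega+\square_\beta)\cap\ell^{-1}\Z^d$ has $N<(d+1)\rho'r^d$ elements. The corresponding exponentials span the same space as $N$ sines and cosines. Let $P_1,\dots,P_N$ be Taylor polynomials of the latter, of degree $O(r)$, with error at most $e^{-r}$ on $W^\theta$. By Lemma~\ref{LemWindow}, each $e^{2\pi i\xi\cdot t}$ with $\xi\in\Omega$ is within $e^{-cr}$ on $W^\theta$ of a combination of the $P_l$.

Condition on the sources outside $W^\theta$. This fixes the number $n$ of sources inside. With probability at least $1-e^{-cr}$, we have $n\ge\rho'r^d$, and at most $Cr^d$ sources lie within distance $2$ of $W^\theta$. If this fails, put $\tilde\mu=\mus$.

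Otherwise, divide the locations by $r$, so that the sources in $W^\theta$ are described by a uniform point $z\in[0,1]^m$ with $m=(d+1)n>N$. Put
\[
\Phi(z)=\Big(\int_{W^\theta}P_l\,d\mus\Big)_{l\le N}.
\]
Obtain $\tilde\mu$ by resampling $z$ from its conditional law given $\Phi(z)$. Then $\tilde\mu$ has the same law as $\mus$ and the same value of $\Phi$. The two Fourier transforms differ by at most $2ne^{-cr}$ on $\Omega$. After decreasing $c$, we get $\|\psi*\tilde\mu-x\|\le e^{-cr}$.

Condition also on the independent randomness used in the resampling and by the estimator. Then $\hat\mu$ is a function of $\Phi(z)$. If $\err(\hat\mu)\le\eta\le1$, then $\hat\mu$ has at most $Cr^d$ atoms within distance $1$ of $W^\theta$. Each coordinate of $z$ is then within $\eta$ of one of their rescaled parameters. By Lemma~\ref{LemFiber} this has probability at most $r^C\eta$, which proves the theorem. \qed

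\begin{proof}[Proof of Lemma~\ref{LemFiber}]
We integrate by parts along the fibers of $\Phi$, in the manner of the van Trees inequality~\cite{GL}. By Cramer's rule there is a nonzero polynomial vector field $v$, of degree at most $ND$, that lies in the kernel of the differential of $\Phi$. For $\eps>0$ put $u_{ij}=v_iv_j/(|v|_2^2+\eps)$. On each line, $u_{ij}$ is a rational function of degree at most $2ND$ with values in $[-1,1]$. Its total variation there is at most $4ND$.

Let $h$ be smooth and nondecreasing, with $|h|\le2\eta$, $h'\le1$, and $h'=1$ on $[-\eta,\eta]$. For smooth $a$ we have
\[
\sum_ju_{ij}\,\partial_j\big[h(z_i-a(\Phi(z)))\big]=u_{ii}\,h'(z_i-a(\Phi(z))) .
\]
Integration by parts, including the boundary terms, gives
\[
\int_{[0,1]^m}u_{ii}\,h'(z_i-a(\Phi(z)))\,dz\le2\eta\,m\,(4ND+2)\le8m^2D\eta .
\]
This extends to Borel $a$ by approximation almost everywhere for the law of $\Phi(z)$. Summing over $i$ and over $a=a_1,\dots,a_k$ gives $\int_E\sum_iu_{ii}\le8km^3D\eta$. As $\eps\to0$, the integrand tends to $1$ almost everywhere.
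\end{proof}

\subsection{Proof of Theorem~\ref{ThmConvex}}

Choose a finite union of closed cubes $V$ and $\beta\in(0,1)$ with $|V|>\rho$ and $V_1\subset\frac12\Omega$. By Proposition~\ref{PropInterp} we may assume that $X$ is $(0,V,e^{O(r)})$-interpolating. Our dual certificate is
\[
Q(t)=\max\{|h(t)|^2:h\in\PW(V_1),\ \|h\|\le1,\ h=0\text{ on }X\}=|V_1|-\sum_{i=1}^M|u_i(t)|^2,
\]
where $(u_i)$ is an orthonormal basis for the span of the reproducing kernels at the sources. The function $Q$ is bounded and vanishes on $X$. Its spectrum lies in $V_1-V_1$, which is a compact subset of $\Omega$ by convexity and symmetry. Write $\Delta(t)=\min\{1,\dist(t,X)\}$. Lemma~\ref{LemAvoid} with $j=0$ gives $Q\ge e^{-O(r)}\Delta^2$.

Inequality~\eqref{EqData} holds with any compact subset of $\Omega$ in place of $U_5$. Apply it to $Q\phi$, with $\phi$ as in Section~\ref{SecMain}. Since $\mu\ge0$, we obtain
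\[
\int\Delta^2\,d\mu\le e^{O(r)}\sigma .
\]
We have $\rho<2^{-d}|\Omega|\le\rhos$, so we may also assume~\eqref{EqKappa}. Given $f$ with $\|f\|_{C^2}\le1$, choose $g\in\PW(U)$ with the same $1$-jets on $X$ and $\|g\|\le\kappa$. Then $|f-g|\le C\kappa\Delta^2$, and therefore
\[
\Big|\int f\,d(\mu-\mus)\Big|\le\Big|\int g\,d(\mu-\mus)\Big|+C\kappa\int\Delta^2\,d\mu\le e^{O(r)}\sigma .
\]
This proves the theorem. \qed

\subsection{Proof of Corollary~\ref{CorAiry}}

For (a), divide the counting measure of the photons by $T$, and let $\tilde x$ be the result of discarding its frequencies outside $\Omega$. Then
\[
\mathbb E\|\tilde x-x\|^2=\frac{|\Omega|}{T}\,\mathbb E\int x\le\frac{|\Omega|M}{T}.
\]
So we may take $\sigma^2=|\Omega|ML/T$, with failure probability at most $1/L$. Apply Theorem~\ref{ThmMain} with $r=\log L$ and a density between $\rho$ and $\rhos$.

For (b), apply Theorem~\ref{ThmConverse} with $r=L$, and put $\tilde x=\psi*\tilde\mu$. The Airy function has mass $O(1/R)$ outside the disk of radius $R$. Hence, for $R\ge4L$,
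\[
\|\tilde x-x\|_{L^1}\le CRe^{-cL}+CM/R .
\]
With $R=e^{cL/2}$ this is at most $e^{-cL/3}$. The Poisson processes of intensities $Tx$ and $T\tilde x$ can therefore be coupled to agree with probability at least $1-Te^{-cL/3}$. An estimator applied to the second process is computed from $\tilde x$ and independent randomness. Since $L$ is proportional to $\sqrt M$, the claim follows from Theorem~\ref{ThmConverse}. \qed

\section{Conclusions and Future Work}

For randomly placed sources, the limit of superresolution is a density. It depends on the instrument only through the volume of its passband, and it equals the value predicted by counting unknowns. We close with four questions that our proofs leave open.

\paragraph{Efficient algorithms.} Problem~\eqref{Primal} is not convex, and we give no polynomial-time method for densities between $2^{-d}|\Omega|$ and $|\Omega|/(d+1)$. In the plane this is the last quarter of the feasible range. We do not know whether the convex program works in any part of it.

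\paragraph{The exponent.} The exponent in the bound $M^C\sigma$ is large, and we have made no attempt to optimize it. Its true behavior as $\rho$ approaches $\rhos$ would describe how to trade photons against density in an experiment.

\paragraph{Worst-case configurations.} Our theorems concern random and randomly perturbed sources. They do not determine the critical separation for worst-case Airy disks asked for in~\cite{CM}.

\paragraph{Unknown point spread functions.} An error of norm $\eps$ in $\psi$ acts as noise of norm at most $M\eps$, so our results tolerate a polynomially small mismatch. It would be interesting to know whether the same critical density holds when $\psi$ must be learned from the image itself.

\end{document}
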